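\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
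\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Motion of skyrmion strings]{Motion of skyrmion strings in a
three-dimensional spin drift-diffusion Landau-Lifshitz system}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The dynamics of thin skyrmion strings is derived from the three-dimensional
Landau-Lifshitz-Gilbert equation, including the spin-transfer torque, the stray
field, and the coupling to a spin drift-diffusion equation. The strings are
closed curves of arbitrary shape. As their thickness tends to zero, the center
line obeys Thiele's equation with line tension. The radius and the internal angle
of the core form a complex field which solves a linear parabolic equation on the
moving curve. Although the problem is energy-supercritical, the magnetization is
shown to stay smooth on every compact time interval on which the curve is smooth
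and embedded and the core field has no zero. The proof rests on a gauged relative
energy and a compactness argument at the scale of the core. As an application,
the blow-up time of thin twisted rings is determined asymptotically.
\end{abstract}

\keywords{Landau-Lifshitz-Gilbert equation, spin-transfer torque, spin
drift-diffusion equation, skyrmion strings, Thiele equation, relative energy.}

\subjclass[2020]{35Q60, 35B25, 35K59, 35B44, 82D40.}

\maketitle

\section{Introduction}\label{sec.intro}

Models which couple spin transport to magnetization dynamics are designed to
predict how a current moves a magnetic texture. Their analysis has mostly
concerned solvability. Zamponi and J\"ungel \cite{ZaJu16} constructed global weak
solutions to a two-dimensional spin drift-diffusion Maxwell-Landau-Lifshitz
system, and related three-dimensional models are treated in
\cite{DJPS20,GaWa07}. These results do not say how a texture moves.

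In a bulk magnet, a basic texture is the skyrmion string, a tube on each cross
section of which the magnetization covers the sphere once. Closed strings are
also called vortex rings, and such rings have been observed \cite{Don21}. In the
physical literature, the motion of strings is computed from collective-coordinate
approximations in the spirit of Thiele \cite{Kra23,Thi73}. In this paper, we
prove a law of motion for thin strings. The core turns out not to be rigid. It
has an evolution equation of its own, and this equation is the key to showing
that the string does not break.

We begin with the model, which is posed in the whole space with the background
magnetization $\e_3$.

\smallskip
{\bf Landau-Lifshitz-Gilbert equation.}
The magnetization $\m:\R^3\times[0,T]\to{\mathbb S}^2$ solves the
Landau-Lifshitz-Gilbert (LLG) equation
\begin{equation}\label{1.m}
  (\alpha+\m\times)\pa_t\m+(\xi+\m\times)(\bv\cdot\na)\m
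  =P_\m\big(\Delta\m+\mu\bH+\beta\s+(h_0+k_0m_3)\e_3\big).
\end{equation}
Here, $P_\m$ is the orthogonal projection onto $\m^\perp$ and $\alpha>0$ is the
Gilbert damping. The second term is the spin-transfer torque of Zhang and Li
\cite{ZhLi04}, with a given spin drift velocity $\bv(x,t)$ and the nonadiabatic
parameter $\xi$. The right-hand side contains the exchange field, the stray field
$\bH$, the spin density $\s$, an applied field, and a uniaxial anisotropy.

In its basic form, the three-dimensional LLG equation has global weak solutions,
which may be non-unique \cite{AlSo92}, and partially regular ones \cite{Mel05}.
Smooth solutions exist locally in time \cite{CaFa01}, and globally if $\na\m$ is
initially small in $L^3$ \cite{Mel12}. They can blow up, in three dimensions even
at arbitrarily small energy \cite{DiWa07}; see \cite{WZZ22} for two dimensions.

\smallskip
{\bf Maxwell and spin drift-diffusion equations.}
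We use the Maxwell equations in the quasi-static approximation. Then the charge
density and the electric field $\E$ do not depend on $\m$ and $\s$, and we regard
$\E$ as given. The remaining equations are
\begin{align}
  &\bH=\cH(\m-\e_3),\quad\mbox{where }\cH=-\na\Delta^{-1}\diver, \label{1.H}\\
  &\pa_t\s-\diver\big(D(\na\s-\s\otimes\E)\big)+\gamma\m\times\s=-\s/\tau,
  \label{1.s}
\end{align}
and we prescribe $\m(0)=\m^0$, $\s(0)=\s^0$. For $\bv=0$ and $h_0=k_0=0$, this is
the three-dimensional quasi-static version of the system in \cite{ZaJu16}, up to
sign conventions and the unit of time. In the absence of a string, it has the
solutions $(\m,\s)=(\e_3,s_*\e_3)$, where
\begin{equation}\label{1.star}
  \pa_ts_*-\diver\big(D(\na s_*-s_*\E)\big)=-s_*/\tau.
\end{equation}
We fix such a background, which need not be small, and set
$q=h_0+k_0+\beta s_*$.

\smallskip
{\bf String equations.}
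Let $\TT$ be a finite disjoint union of copies of $\R/{\mathbb Z}$, and let
$X(\cdot,t):\TT\to\R^3$ be a smooth family of embeddings with images $\Gamma_t$.
We write $\sigma$ for the parameter, $\ell$ for the arc length, $\bt=\pa_\ell X$
for the tangent, and $\kappa=\pa_\ell\bt$ for the curvature vector. The
parametrization is chosen such that the velocity $V=\pa_tX$ is normal. Let $\n_1$,
$\n_2=\bt\times\n_1$ be a smooth orthonormal frame of the normal bundle, and set
$$
  \n=\n_1+i\n_2,\quad \e=\e_1+i\e_2,\quad
  \omega_0=\pa_t\n_1\cdot\n_2,\quad \omega_1=\pa_\ell\n_1\cdot\n_2.
$$
The dot product is bilinear on $\CC^3$. We identify a normal vector $Y$ with the
complex number $\n\cdot Y$, so that multiplication by $i$ corresponds to
$\bt\times$. The covariant derivatives of normal fields are
$\na_t=\pa_t+i\omega_0$ and $\na_\ell=\pa_\ell+i\omega_1$.

A string is described by $X$ and a normal field $\zeta$, which we call the core
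field. With $v^\perp=\n\cdot\bv$, the limit equations read
\begin{align}
  &(\alpha+i)V=\kappa+(\xi+i)v^\perp, \label{1.V}\\
  &(\alpha+i)\na_t\zeta+(\xi+i)\big((\bv\cdot\bt)\na_\ell\zeta-\Sigma\zeta\big)
  =\na_\ell^2\zeta+\Big(\frac12|\kappa|^2-q\Big)\zeta-\mu\cN\zeta, \label{1.zeta}
\end{align}
where all coefficients are evaluated on $\Gamma_t$ and
$$
  \Sigma=\frac12\big(\diver\bv-\bt\cdot(\bt\cdot\na)\bv+i\,\bt\cdot\curl\bv\big),
  \quad
  \cN\zeta=\frac{1+(\bt\cdot\e_3)^2}{4}\,\zeta+\frac{(\e\cdot\n)^2}{8}\,\bar\zeta.
$$
Both equations are independent of the frame. Equation \eqref{1.V} is Thiele's
force balance $\alpha V+\bt\times V=\kappa+\xi v^\perp+\bt\times\bv$, a forced
combination of the curve shortening flow and the binormal flow. In
\eqref{1.zeta}, $\Sigma$ is the rate at which the current dilates and rotates the
normal plane, and $\cN$ is the demagnetizing tensor of the core. For instance, if
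$\bt=-\e_3$ and $\n=\bar\e$, then $\cN\zeta=\re\zeta$, so that the stray field
acts on N\'eel cores and not on Bloch cores. Since $\alpha>0$, equation
\eqref{1.V} is strongly parabolic for normal graphs and is solvable for a short
time. The linear equation \eqref{1.zeta} can be solved as long as the curve is
smooth.

Rigorous motion laws for the LLG equation are known for vortices in the plane
\cite{KMM11,KMMS11} and for planar chiral skyrmions driven by a current
\cite{DoMe17}. In three dimensions, Lin and Wei \cite{LiWe10} constructed
traveling vortex rings for the undamped easy-plane equation. For the harmonic map
heat flow, concentration sets move by a weak mean curvature flow \cite{LiWa02},
and there are axisymmetric solutions which blow up on a circle \cite{DPPW19}.
The first of these two results uses the parabolic monotonicity formula, which is
not available in the presence of precession.

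Filament laws are also known for Ginzburg-Landau equations; see \cite{BOS06} for
the heat flow and \cite{DJMW26,Jer02} for the Gross-Pitaevskii equation. In
particular, del Pino, Juneman, Musso, and Wei \cite{DJMW26} recently constructed
solutions whose filaments follow any given smooth closed embedded binormal flow.
In these models, a potential fixes the size of the core and solutions are
globally smooth. Neither is true for \eqref{1.m}. The exchange energy of a cross
section is scale invariant, so that no energy barrier keeps the core from
collapsing. To our knowledge, no motion law for strings of general shape has been
derived from the LLG equation, and equation \eqref{1.zeta} is new.

\smallskip
{\bf Main results.}
Let $H^\infty=\bigcap_kH^k(\R^3)$. We assume that
\begin{align}
  &\alpha,\,D,\,\tau>0,\quad \beta,\,\gamma,\,\mu,\,\xi,\,h_0,\,k_0\in\R,\quad
  s_*(0)\in H^\infty, \label{hypo.1}\\
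  &\bv,\ \E\mbox{ and all their derivatives are bounded in }\R^3\times[0,\infty),
  \label{hypo.2}\\
  &(X,\zeta)\mbox{ is a smooth solution to \eqref{1.V}-\eqref{1.zeta} on }[0,T],
  \ \Gamma_t\mbox{ is embedded},\ |\zeta|>0. \label{hypo.3}
\end{align}
Choose $r>0$ such that for each $t\in[0,T]$, the map
$$
  \Phi(\sigma,y,t)=X+\re(y\zeta)\,\n_1+\im(y\zeta)\,\n_2,\quad
  \sigma\in\TT,\ y\in\CC,\ |y|\le3r,
$$
is an embedding. It defines coordinates $(\sigma,y)$ near $\Gamma_t$. Let
$\chi=\chi(|y|)\in[0,1]$ be a smooth function which equals one for $|y|\le r$ and
zero for $|y|\ge2r$. The string of thickness $\lambda>0$ is
\begin{equation}\label{1.prof}
  \m_\lambda=Q\Big(\frac{\lambda\chi}{y}\Big),\quad\mbox{where }
  Q(\psi)=\frac{(2\re\psi,\,2\im\psi,\,1-|\psi|^2)}{1+|\psi|^2},
\end{equation}
extended by $\e_3$. Near $\Gamma_t$, its cross sections are Belavin-Polyakov
skyrmions \cite{BePo75} with radius $\lambda|\zeta|$ and internal angle
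$\arg\zeta$. We consider initial data with $|\m^0|=1$, $\m^0-\e_3\in H^\infty$,
$\s^0\in H^\infty$, and
\begin{align}
  &\|\na(\m^0-\m_\lambda)\|_2+\big\|(1+|\na\m_\lambda|)(\m^0-\m_\lambda)\big\|_2
  +\|\s^0-s_*\e_3\|_2\le C_0\lambda, \label{hypo.4}\\
  &\lambda\|\na\m^0\|_\infty+\lambda^2\|\na^2\m^0\|_\infty+\|\s^0\|_\infty\le C_0.
  \label{hypo.5}
\end{align}
Here, $\m_\lambda$ and $s_*$ are evaluated at $t=0$, $\|\cdot\|_p$ is the norm of
$L^p(\R^3)$, and $C_0$ is an arbitrary constant. The pair $(\m_\lambda,s_*\e_3)$
itself is admissible if $C_0$ is large. A different choice of $r$ or $\chi$ only
changes $C_0$.

\begin{theorem}[Motion of skyrmion strings]\label{thm.main}
Let \eqref{hypo.1}-\eqref{hypo.3} hold and let $C_0>0$. There exist $\lambda_0$,
$C>0$ such that for all $0<\lambda<\lambda_0$ and all initial data satisfying
\eqref{hypo.4}-\eqref{hypo.5}, the solution to \eqref{1.m}-\eqref{1.s} exists and
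is smooth on the whole interval $[0,T]$. It has the following properties.
\begin{enumerate}[\rm (i)]
\item For all $t\in[0,T]$,
$$
  \|\m(t)-\m_\lambda(t)\|_2+\|\s(t)-s_*(t)\e_3\|_2\le C\lambda.
$$
\item For all $t\in[0,T]$ and $\varphi\in W^{1,\infty}(\R^3)$,
$$
  \bigg|\frac12\int_{\R^3}\varphi|\na\m(t)|^2dx-4\pi\int_{\Gamma_t}\varphi\,d\ell\bigg|
  \le C\lambda\|\varphi\|_{W^{1,\infty}}.
$$
\item There are shifts $y_\lambda(\sigma,t)\in\CC$ with $|y_\lambda|\le C$ such
that, as $\lambda\to0$,
\begin{align*}
  \m\big(\Phi(\sigma,\lambda(y_\lambda+y),t),t\big)&\to Q(1/y)
  \quad\mbox{in }C^1_{\rm loc}(\CC),\\
  \lambda\|\na\m(t)\|_\infty&\to\frac{2\sqrt2}{\min_\sigma|\zeta(\sigma,t)|},
\end{align*}
uniformly in $\sigma$, $t$, and the initial data.
\end{enumerate}
\end{theorem}

No symmetry is assumed, and the strings may be knotted or linked. The local
theory guarantees a lifespan of order $\lambda^2$ only, so the existence up to
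time $T$ is an essential part of the statement. Since $\|\m_\lambda-\e_3\|_2$ is
of order $\lambda|\log\lambda|^{1/2}$, estimate (i) identifies the far field of
the string. Part (iii) locates the core up to a multiple of its radius and shows
that its radius and angle are those predicted by \eqref{1.zeta}.

Our second result shows that the time interval in Theorem \ref{thm.main} cannot
be enlarged in general. It concerns the basic equation
\begin{equation}\label{1.pure}
  (\alpha+\m\times)\pa_t\m=\Delta\m+|\na\m|^2\m.
\end{equation}

\begin{theorem}[Blow-up time of twisted rings]\label{thm.ring}
Let $\Gamma_0$ be a circle of radius $R_0$, parametrized with constant speed and
equipped with its Frenet frame. Let $\zeta(\sigma,0)=e^{2\pi ij\sigma}$ with an
integer $j\neq0$. For small $\lambda$, the smooth solution to \eqref{1.pure} with
$\m^0=\m_\lambda(0)$ has a finite maximal time of existence $T_\lambda$, and
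$$
  \lim_{\lambda\to0}T_\lambda=\frac{1+\alpha^2}{2\alpha}R_0^2.
$$
\end{theorem}

The core field can also vanish while the curve is still smooth. Then the limit of
$\lambda\|\na\m\|_\infty$ diverges, but we do not prove that a singularity forms
at that time; see Remark \ref{rem.pinch}. The undamped case, the
Dzyaloshinskii-Moriya interaction, and the time-dependent Maxwell equations are
not covered.

Section \ref{sec.strat} introduces the relative energy and outlines the argument.
Theorem \ref{thm.main} is proved in Section \ref{sec.proof}, and rings are
studied in Section \ref{sec.ring}.

\section{Strategy of the proof of Theorem \ref{thm.main}}\label{sec.strat}

We regard the tangent plane $\m^\perp$ as a complex line by setting
$i\w=\m\times\w$. With this convention, $Q$ is holomorphic. The covariant
derivatives $\cD_j=P_\m\pa_j$ of tangent fields commute with $i$, and
$\cD_j\pa_k\m$ is symmetric in $j$, $k$ with trace $P_\m\Delta\m$. The tangent
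field
$$
  \K=\K(\m)=m_3\m-\e_3=-P_\m\e_3
$$
generates the dilations of the stereographic coordinate: if $\m=Q(\psi)$, then
$\pa_j\m=(\pa_j\psi/\psi)\K$. It satisfies
\begin{equation}\label{2.K}
  \cD_j\K=m_3\pa_j\m,\quad |\K|\le|\m-\e_3|.
\end{equation}

Each of the maps $Q(c/y)$, $c\in\CC$, solves the first-order system
$\na\m=-(\na y/y)\K(\m)$. We measure how far a solution to \eqref{1.m} is from
satisfying this system. To this end, we construct a complex vector field $A$,
which is a small correction of $-\na y/y$, and a Hermitian matrix field $M\ge0$,
which degenerates on $\Gamma_t$ in the direction $\na y$. Summing over repeated
indices, we define
$$
  \p_j=\pa_j\m-A_j\K,\quad (M\p)_j=M_{jk}\p_k,\quad h=\langle M\p,\p\rangle,
$$
where $\langle\cdot,\cdot\rangle$ is the real Euclidean product. The relative
energy is
\begin{equation}\label{2.F}
  \cF(t)=\frac12\int_{\R^3}h\,dx+\|\m-\m_\lambda\|_2^2+\|\s-s_*\e_3\|_2^2+\lambda^2.
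\end{equation}

For $A=0$, the density $h/2$ would be the exchange energy minus the topological
vorticity, tested against an extension of $\bt$. This is the analogue of the
functionals used by Jerrard and Smets \cite{JeSm15} for the binormal flow and by
Fischer, Laux, and Simon \cite{FLS20} for the Allen-Cahn equation. Its positivity
is the Belavin-Polyakov inequality \cite{BePo75}, of which gauged versions are
well known \cite{Sch95}. However, that functional is of order
$\lambda^2|\log\lambda|$ on $\m_\lambda$. The singular field $A$ removes the
logarithm, and this gain is what allows us to control the core.

The {\em first step} is the construction of $A$ and $M$ (Sections
\ref{sec.stray}-\ref{sec.AM}). Here the string equations appear. They are the
conditions under which the linearization of \eqref{1.m} at $\e_3$ has an
approximate solution with the pole $1/y$ along $\Gamma_t$.

In the {\em second step}, we show that $\cF(t)\le C\lambda^2$ as long as the
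solution is smooth (Section \ref{sec.rel}). It follows that every cross section
of $\m$, rescaled by $\lambda$, lies at bounded $L^2$ distance from $Q(1/y)$
(Section \ref{sec.cross}).

The {\em third step} is a continuity argument (Section \ref{sec.end}). As long as
$\lambda|\na\m|$ is bounded, the rescaled cross sections converge in
$C^1_{\rm loc}$ to holomorphic maps of degree one. Since $1/y$ is not square
integrable at infinity, the only such maps at finite $L^2$ distance from $Q(1/y)$
are its translates. This improves the gradient bound and excludes blow-up. The
infinite $L^2$ norm of the dilation mode is familiar from lumps and semilocal
strings in field theory \cite{ShYu06,War85}.

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

The constants $C$ and those implied by $O(\cdot)$ are independent of $\lambda$,
of $t\in[0,T]$, and of the admissible initial data. We set
$d=\min\{1,\operatorname{dist}(x,\Gamma_t)\}$ and $\cT=\{|y|<r\}$. In $\cT$, the
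functions $d$ and $|y|$ are comparable. Since $\m_\lambda-\e_3$ has bounded
support and is of size $O(\min\{1,\lambda/d\})$, and since
$1-m_3=|\m-\e_3|^2/2$, every map $\m$ into the sphere satisfies
\begin{equation}\label{3.basic}
  \|d^{1/2}\K\|_2+\|1-m_3\|_2\le C(\lambda+\|\m-\m_\lambda\|_2).
\end{equation}

\subsection{Tubular coordinates and the stray field}\label{sec.stray}

Let $z=y\zeta=|z|e^{i\theta}$ be the Euclidean normal coordinate, so that
$x=X+\re z\,\n_1+\im z\,\n_2$. We write $\pa$, $\bar\pa$ for the Wirtinger
derivatives in $z$ and set $J=1-\re(\bar\kappa z)$ and
$\delta=\pa_\ell-\omega_1\pa_\theta$. Then $\delta x=J\bt$, the volume element is
$J\,d\ell\,dz$, and
\begin{equation}\label{3.coord}
\begin{aligned}
  \na&=\n\pa+\bar\n\bar\pa+\bt J^{-1}\delta,\\
  \diver B&=J^{-1}\big(\pa(J\n\cdot B)+\bar\pa(J\bar\n\cdot B)
  +\delta(\bt\cdot B)\big),\\
  \Delta&=4\pa\bar\pa-J^{-1}(\kappa\pa+\bar\kappa\bar\pa)
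  +J^{-1}\delta J^{-1}\delta,\\
  \pa_t|_x&=\pa_t|_{\sigma,z}-\omega_0\pa_\theta-(V\pa+\bar V\bar\pa)+O(d)\,\delta.
\end{aligned}
\end{equation}

Our first lemma shows that the stray field acts on a thin string like a local
term.

\begin{lemma}[Stray field]\label{lem.stray}
There is a bounded complex function $\eta$, which in $\cT$ has the form
\begin{equation}\label{3.eta}
  \eta=-\frac{\cN\zeta}{\zeta}+c_1\frac{\bar z}{z}+c_2\frac{z}{\bar z}
  +c_3\frac{z^2}{\bar z^2}
\end{equation}
with smooth coefficients $c_j(\sigma,t)$, such that for all
$\m:\R^3\to{\mathbb S}^2$ with $\m-\e_3\in L^2$,
$$
  \|P_\m\cH(\m-\e_3)-\eta\K(\m)\|_2\le C(\lambda+\|\m-\m_\lambda\|_2).
$$
\end{lemma}

\begin{proof}
We define
$$
  \mathbf G=2\chi\re\frac{\bar\e\zeta}{z},\quad
  \phi=\frac\zeta4\Big((\bar\e\cdot\n)\frac{\bar z}{z}
  +(\bar\e\cdot\bar\n)\log|z|^2\Big),\quad
  \bH_*=-2\chi\re(\n\pa\phi+\bar\n\bar\pa\phi).
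$$
Since $\bar\pa(\bar z/z)=\pa\log|z|^2=1/z$ in the sense of distributions,
$$
  4\pa\bar\pa\phi=\zeta\big((\bar\e\cdot\n)\pa+(\bar\e\cdot\bar\n)\bar\pa\big)\frac1z.
$$
Thus, the normal part of $\bar\e\zeta/z-\n\pa\phi-\bar\n\bar\pa\phi$ is
divergence-free in each normal plane, including the origin. By \eqref{3.coord},
the distribution $\diver(\mathbf G+\bH_*)$ is a function of size $O(1/d)$ with
bounded support. It belongs to $L^{6/5}$, and the Sobolev inequality gives
$\|\cH(\mathbf G+\bH_*)\|_2\le C$. Next, $\bH_*$ differs from
$-\na(2\chi\re\phi)$ by a function with at most a logarithmic singularity.
Since $\cH$ acts on gradients as $-1$, we have $\|\cH\bH_*+\bH_*\|_2\le C$.
Therefore,
\begin{equation}\label{3.HG}
  \|\cH\mathbf G-\bH_*\|_2\le C.
\end{equation}

Let $\rho_\lambda$ be a standard mollifier of radius $\lambda$. Both
$W=\mathbf G$ and $W=\bH_*$ satisfy $|W|\le C/d$ and $|\na W|\le C/d^2$. Hence,
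$\rho_\lambda*W-1_{\{d>\lambda\}}W$ is $O(\lambda/d^2)$ for $d>2\lambda$ and
$O(1/\lambda)$ elsewhere, so it is bounded in $L^2$. The expansion
$Q(\psi)=\e_3+2\re(\bar\e\psi)+O(|\psi|^2)$ gives
$\|\m_\lambda-\e_3-\lambda1_{\{d>\lambda\}}\mathbf G\|_2\le C\lambda$. As $\cH$
is bounded in $L^2$ and commutes with convolutions, \eqref{3.HG} implies that
\begin{equation}\label{3.Hm}
  \|\cH(\m-\e_3)-\lambda1_{\{d>\lambda\}}\bH_*\|_2
  \le C\lambda+\|\m-\m_\lambda\|_2.
\end{equation}

We set $\eta=\frac12y\,\e\cdot\bH_*$. Formula \eqref{3.eta} follows from
$$
  \pa\phi=\frac\zeta4\Big(\frac{\bar\e\cdot\bar\n}{z}
  -(\bar\e\cdot\n)\frac{\bar z}{z^2}\Big),\quad
  \bar\pa\phi=\frac\zeta4\Big(\frac{\bar\e\cdot\n}{z}
  +\frac{\bar\e\cdot\bar\n}{\bar z}\Big)
$$
and $|\e\cdot\n|^2+|\bar\e\cdot\n|^2=2(1+(\bt\cdot\e_3)^2)$. The map
$\w\mapsto\e\cdot\w$ is a complex linear isometry from $\e_3^\perp$ to $\CC$, and
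$\e\cdot\K(\m_\lambda)=2\lambda/y+O(\lambda^2/d^2)$ in $\cT\cap\{d>\lambda\}$.
Consequently, the difference
$$
  \eta\K(\m_\lambda)-\lambda1_{\{d>\lambda\}}P_{\m_\lambda}\bH_*
$$
is $O(\min\{1,\lambda^2/d^2\})$ in $\cT$, and it is $O(\lambda)$ with bounded
support outside $\cT$. Its $L^2$ norm is at most $C\lambda$. Since $\eta$ and
$\lambda1_{\{d>\lambda\}}\bH_*$ are bounded, replacing $\m_\lambda$ by $\m$ in
this difference changes it by $O(|\m-\m_\lambda|)$. Together with \eqref{3.Hm},
this proves the lemma.
\end{proof}

\subsection{Construction of the fields $A$ and $M$}\label{sec.AM}

Let $U$ be a smooth, compactly supported velocity field with
$U(\Phi,t)=\pa_t\Phi$ for $|y|\le2r$. We denote by $\dot u=\pa_tu+U\cdot\na u$
the material derivative. For $|y|\le2r$, this is the time derivative at fixed
$(\sigma,y)$. In particular, $\dot y=0$ there, and $\dot\m_\lambda=0$ everywhere.
We set $B_{jk}=\pa_jU_k$, $(\diver M)_k=\pa_jM_{jk}$, and
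$$
  b=(\xi+i)\bv-(\alpha+i)U,\quad A'=\dot A+BA,\quad
  M'=\dot M+M\diver U-B^\top M-MB.
$$

\begin{lemma}[The fields $A$ and $M$]\label{lem.AM}
There exist a complex vector field $A$, smooth away from $\Gamma_t$, and a smooth
Hermitian matrix field $M$, both independent of $\lambda$, such that $\re M=I$,
$d^2/C\le M\le2$, and $A=0$, $M=I$ outside $\{|y|<2r\}$. In $\cT$, they have the
following properties.
\begin{enumerate}[\rm (a)]
\item Every $p\in\CC^3$ can be written as $p=c\na y+\tilde p$ with
$d|c|+|\tilde p|\le C\langle Mp,p\rangle^{1/2}$.
\item $M'\na y=O(d^2)$ and $(\diver M+b)\cdot\na y=O(d)$.
\item Away from $\Gamma_t$, $A$ is locally a gradient, and $A=a\na y+O(d)$ with a
scalar $a=O(1/d)$. Moreover, $MA=O(d)$, $A\cdot A=O(1)$, and $A'=O(d^{1/2})$.
\item $b\cdot A+q-\diver A-A\cdot A=\mu\eta+O(d^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Step 1: The matrix $M$.} Let $N=\pa_\sigma\Phi/|\pa_\sigma\Phi|$ and
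$f=\chi e^{-|y|^2}$, and define
$$
  Mp=p-ifN\times p,\quad p\in\CC^3.
$$
The Hermitian map $iN\times$ has the eigenvalues $0$ and $\pm1$. Thus, $M$ has
the eigenvalues $1$ and $1\mp f$, and $1-f$ is comparable to $d^2$. Since
$N\cdot\na y=0$, we can split $\na y=a_++a_-$, where $iN\times a_\pm=\pm a_\pm$.
We have $a_\pm\cdot a_\pm=0$ and $|\na y\cdot\na y|=2|a_+||a_-|$. By
\eqref{3.coord},
\begin{equation}\label{3.nay}
  \na y=\n/\zeta+O(d)\,\bt,\quad\mbox{hence}\quad \na y\cdot\na y=O(d^2).
\end{equation}
On $\Gamma_t$, we have $N=\bt$ and $i\bt\times\n=\n$, so that
$a_+=\n/\zeta\neq0$. It follows that $a_-=O(d^2)$ and
\begin{equation}\label{3.My}
  M\na y=(1-f)a_++(1+f)a_-=O(d^2).
\end{equation}
Near $\Gamma_t$, let $ca_+$ be the orthogonal projection of $p$ onto $\CC a_+$.
Then $\langle Mp,p\rangle\ge(1-f)|ca_+|^2+|p-ca_+|^2$, which gives (a). Away from
$\Gamma_t$, we may take $c=0$.

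Differentiating $\dot y=0$ yields $(\na y)\dot{}=-B\na y$, and therefore
$$
  M'\na y=(M\na y)\dot{}+(\diver U-B^\top)M\na y.
$$
By \eqref{3.My}, $M\na y$ is a smooth function of $(\sigma,y,t)$ which vanishes
to second order at $y=0$. The same is true for its time derivative, and the first
claim of (b) follows. Next, $\diver(M\na y)=(\diver M)\cdot\na y+\Delta y$
vanishes on $\Gamma_t$. Using $U\cdot\na y=-\pa_ty$ and \eqref{3.coord}, we find
on $\Gamma_t$ that
$$
  (\diver M+b)\cdot\na y=(\alpha+i)\pa_ty+(\xi+i)\bv\cdot\na y-\Delta y
  =\frac{-(\alpha+i)V+(\xi+i)v^\perp+\kappa}{\zeta}.
$$
This is zero by \eqref{1.V}, which proves (b).

{\em Step 2: The pole.} Let $F=1/y=\zeta/z$ and $A_0=\na F/F=-\na y/y$. Since
$\dot F=0$,
$$
  b\cdot A_0-\diver A_0-A_0\cdot A_0
  =\frac1F\big((\alpha+i)\pa_tF+(\xi+i)\bv\cdot\na F-\Delta F\big).
$$
We have $\delta F=\na_\ell\zeta/z$,
$J^{-1}=1+\frac12(\bar\kappa z+\kappa\bar z)+O(d^2)$, and
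$\n\cdot\bv(x)=v^\perp+\Sigma z+\Sigma_1\bar z+O(d^2)$ for some smooth
$\Sigma_1(\sigma,t)$. Hence, \eqref{3.coord} gives
\begin{align*}
  \pa_tF&=\frac{V\zeta}{z^2}+\frac{\na_t\zeta}{z}+O(1),\\
  \bv\cdot\na F&=-\frac{v^\perp\zeta}{z^2}
  +\frac{(\bv\cdot\bt)\na_\ell\zeta-\Sigma\zeta}{z}
  -\Sigma_1\zeta\frac{\bar z}{z^2}+O(1),\\
  \Delta F&=\frac{\kappa\zeta}{z^2}
  +\frac{\na_\ell^2\zeta+\frac12|\kappa|^2\zeta}{z}
  +\frac{\kappa^2\zeta}{2}\frac{\bar z}{z^2}+O(1).
\end{align*}
The multiples of $1/z^2$ cancel by \eqref{1.V}, and the multiples of $1/z$ are
evaluated by \eqref{1.zeta}. In view of \eqref{3.eta}, we arrive at
\begin{equation}\label{3.res}
  b\cdot A_0+q-\diver A_0-A_0\cdot A_0-\mu\eta
  =c_4\frac{\bar z}{z}+c_5\frac{z}{\bar z}+c_6\frac{z^2}{\bar z^2}+O(d)
\end{equation}
with smooth $c_j(\sigma,t)$. The role of \eqref{1.zeta} is that the leading part
of the right-hand side contains no term independent of $\theta$.

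{\em Step 3: The corrector.} We set
$$
  g=-\frac{c_4}{8}\bar z^2+\frac{c_5}{4}z^2\log|z|^2-\frac{c_6}{8}\frac{z^3}{\bar z},
  \quad A=\chi(A_0+\na g).
$$
Then $\pa g=O(d^{1/2})$, while $\bar\pa g$, $\delta g$, and $\delta^2g$ are
$O(d)$. By \eqref{3.coord} and \eqref{3.nay},
$$
  b\cdot\na g-\Delta g-2A_0\cdot\na g-\na g\cdot\na g
  =-4\pa\bar\pa g+\frac4z\bar\pa g+O(d^{1/2}).
$$
The operator $-4\pa\bar\pa+(4/z)\bar\pa$ maps $\bar z^2$, $z^2\log|z|^2$, and
$z^3/\bar z$ to $8\bar z/z$, $-4z/\bar z$, and $8z^2/\bar z^2$, respectively.
Adding \eqref{3.res}, we obtain (d).

By \eqref{3.nay}, $\na g=\zeta(\pa g)\na y+O(d)$, so that $A=a\na y+O(d)$ in $\cT$
with $a=-1/y+\zeta\pa g$. The bounds on $MA$ and $A\cdot A$ follow from
\eqref{3.My} and \eqref{3.nay}. Finally, $(\na u)'=\na\dot u$ for every function
$u$, and so $A'=\na\dot g$ in $\cT$. The function $g$ is a combination of
$\bar y^2$, $y^2$, $y^2\log|y|$, and $y^3/\bar y$ with coefficients that are
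smooth in $(\sigma,t)$. The same holds for $\dot g$, and therefore
$A'=O(d^{1/2})$.
\end{proof}

\subsection{The relative energy estimate}\label{sec.rel}

We call a solution smooth if $\m-\e_3$ and $\s$ are smooth functions of time with
values in $H^k(\R^3)$ for every $k$. For such a solution, $M\p$ and $h$ are
bounded, since $MA=O(d)$ and $\bar A\cdot MA=O(1)$. As $\m^\perp$ is a complex
line, Lemma \ref{lem.AM}(a) applies to $\p$, with a tangent vector in place of
$c$.

\begin{proposition}[Relative energy estimate]\label{prop.rel}
Let $(\m,\s)$ be a smooth solution on $[0,t_1]\subset[0,T]$ whose initial data
satisfy \eqref{hypo.4}. Then
$$
  \sup_{0\le t\le t_1}\cF(t)+\int_0^{t_1}\|\dot\m\|_2^2\,dt\le C\lambda^2.
$$
\end{proposition}

\begin{proof}
{\em Step 1: The time derivative.} By \eqref{2.K},
$$
  P_\m\dot\p_j=\cD_j\dot\m-m_3A_j\dot\m-B_{jk}\p_k-A_j'\K.
$$
The set $\Omega_\eps=\R^3\setminus\{|y|\le\eps\}$ is transported by $U$. We
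differentiate the integral over this set and integrate by parts:
\begin{equation}\label{3.dh}
  \frac{d}{dt}\,\frac12\int_{\Omega_\eps}h\,dx
  =\int_{\Omega_\eps}\Big(-\langle\mathbf L,\dot\m\rangle
  +\frac12\langle M'\p,\p\rangle-\langle M\p,A'\K\rangle\Big)dx+I_\eps,
\end{equation}
where
$$
  \mathbf L=\cD_j(M\p)_j+m_3\bar A_j(M\p)_j.
$$
The boundary term satisfies $|I_\eps|\le\int_{\pa\Omega_\eps}|M\p||\dot\m|$. For
the fixed smooth solution, it tends to zero uniformly in time as $\eps\to0$.

Outside $\cT$, we have $|\p|^2\le Ch$ and $d\ge1/C$. In $\cT$, we use Lemma
\ref{lem.AM}(a)-(c) and the fact that $M'$ is Hermitian. This gives, everywhere,
\begin{equation}\label{3.pt}
\begin{aligned}
  &|\langle M'\p,\p\rangle|\le Ch,\quad
  |\langle M\p,A'\K\rangle|\le Ch^{1/2}d^{1/2}|\K|,\\
  &|(\diver M+b)\cdot\p|+|MA|\,|\p|\le Ch^{1/2}.
\end{aligned}
\end{equation}

{\em Step 2: Use of the LLG equation.} Again by \eqref{2.K},
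$$
  \cD_j\p_k=\cD_j\pa_k\m-(\pa_jA_k+m_3A_jA_k)\K-m_3A_k\p_j.
$$
In $\cT$, the first two terms are symmetric in $j$, $k$, and the symmetric part
of $M$ is the identity. Therefore,
\begin{equation}\label{3.L}
  \mathbf L=P_\m\Delta\m+\big(\diver M+m_3(\overline{MA}-MA)\big)\cdot\p
  -(\diver A+m_3A\cdot A)\K.
\end{equation}
Outside $\cT$, this holds up to an error $O(|\K|)$. Let $\tilde\s=\s-s_*\e_3$.
Inserting $\pa_t\m=\dot\m-U\cdot\na\m$ and $\na\m=\p+A\K$ into \eqref{1.m}, we
obtain
$$
  P_\m\Delta\m=(\alpha+i)\dot\m+b\cdot\p+\big(b\cdot A+q-k_0(1-m_3)\big)\K
  -P_\m(\mu\bH+\beta\tilde\s).
$$
Then \eqref{3.L} becomes
\begin{align*}
  \mathbf L-(\alpha+i)\dot\m
  &=\big(\diver M+b+m_3(\overline{MA}-MA)\big)\cdot\p\\
  &\phantom{xx}{}+(b\cdot A+q-\diver A-A\cdot A-\mu\eta)\K\\
  &\phantom{xx}{}+(1-m_3)(A\cdot A-k_0)\K+\mu(\eta\K-P_\m\bH)-\beta P_\m\tilde\s.
\end{align*}
The first line is $O(h^{1/2})$ by \eqref{3.pt}. The second line, as well as the
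error outside $\cT$, is $O(d^{1/2}|\K|)$ by Lemma \ref{lem.AM}(d). Since
$A\cdot A$ is bounded, estimate \eqref{3.basic} and Lemma \ref{lem.stray} yield
$$
  \|\mathbf L-(\alpha+i)\dot\m\|_2\le C\cF^{1/2}.
$$
We insert this bound and \eqref{3.pt} into \eqref{3.dh} and observe that
$\langle(\alpha+i)\dot\m,\dot\m\rangle=\alpha|\dot\m|^2$. After applying Young's
inequality, integrating in time, and letting $\eps\to0$, we find that
\begin{equation}\label{3.h}
  \frac12\int_{\R^3}h(t)\,dx+\frac\alpha2\int_0^t\|\dot\m\|_2^2\,dt'
  \le\cF(0)+C\int_0^t\cF\,dt'.
\end{equation}

{\em Step 3: The $L^2$ terms.} Since $\dot\m_\lambda=0$,
\begin{equation}\label{3.l2}
  \frac{d}{dt}\|\m-\m_\lambda\|_2^2
  =\int_{\R^3}\big(2(\m-\m_\lambda)\cdot\dot\m+|\m-\m_\lambda|^2\diver U\big)dx
  \le\frac\alpha4\|\dot\m\|_2^2+C\cF.
\end{equation}
By \eqref{1.s} and \eqref{1.star}, $\tilde\s$ solves \eqref{1.s} with the
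additional source $-\gamma s_*(\m-\e_3)\times\e_3$. We test this equation with
$\tilde\s$, so that the precession term drops out. Using
$\|\m_\lambda-\e_3\|_{6/5}\le C\lambda$ and
$\|\tilde\s\|_6\le C\|\na\tilde\s\|_2$, we obtain
$$
  \frac12\frac{d}{dt}\|\tilde\s\|_2^2+D\|\na\tilde\s\|_2^2
  \le C(\|\tilde\s\|_2+\lambda)\|\na\tilde\s\|_2
  +C\|\m-\m_\lambda\|_2\|\tilde\s\|_2.
$$
Thus, $(d/dt)\|\tilde\s\|_2^2\le C\cF$. Combining this inequality with
\eqref{3.h} and \eqref{3.l2}, Gronwall's lemma bounds the left-hand side of the
assertion by $C\cF(0)$.

{\em Step 4: The initial value.} For the map $\m_\lambda$, we have
$\p=-(\na g)\K(\m_\lambda)=O(\lambda d^{-1/2})$ in $\cT$. Elsewhere,
$\p=O(\lambda)$ with bounded support. Hence, its $L^2$ norm is $O(\lambda)$. In
the expression $M^{1/2}\p=M^{1/2}\na\m-(M^{1/2}A)\K(\m)$, the coefficients
$M^{1/2}$ and $M^{1/2}A$ are bounded, and $i$ acts as $\m\times$. Replacing
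$\m_\lambda$ by $\m^0$ therefore changes it by at most
$$
  C|\na(\m^0-\m_\lambda)|+C(1+|\na\m_\lambda|)|\m^0-\m_\lambda|.
$$
By \eqref{hypo.4}, we conclude that $\cF(0)\le C\lambda^2$.
\end{proof}

\subsection{Estimates on cross sections}\label{sec.cross}

In $\cT$, we now view $\m$ as a function of $(\sigma,y,t)$. We write $\pa_1$,
$\pa_2$ for the derivatives with respect to $\re y$, $\im y$, and $dy$ for the
area element. Let
$$
  \varrho=h^{1/2}+d|\K|,\quad \chi_1=\chi(2|y|),\quad
  \mathcal E(\sigma,t)=\frac12\int_\CC\chi_1|\na_y\m|^2dy.
$$

\begin{lemma}[Cross sections]\label{lem.cross}
Under the assumptions of Proposition \ref{prop.rel}, we have for $t\le t_1$,
\begin{align}
  &\|\varrho\|_2\le C\lambda,\quad d|\na\m|\le C(\varrho+|\K|)\ \mbox{ in }\R^3,
  \label{4.a}\\
  &|\pa_\sigma\m|+|\pa_1\m+\m\times\pa_2\m|\le C\varrho\ \mbox{ in }\cT,
  \label{4.b}\\
  &\sup_{\sigma}\int_{|y|<r}|\m-Q(\lambda/y)|^2dy\le C\lambda^2, \label{4.c}\\
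  &|\mathcal E(\sigma,t)-4\pi|\le C\lambda+C\int_{|y|<r}\varrho^2dy
  \quad\mbox{for all }\sigma\in\TT. \label{4.d}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{4.a} follows from Proposition \ref{prop.rel}, \eqref{3.basic},
$M\ge d^2/C$, and $A=O(1/d)$. By Lemma \ref{lem.AM}(a) and (c), we can write
$\na\m=\p+A\K=(\na y)\w+O(\varrho)$ in $\cT$ with a tangent vector $\w$. This
means that $\pa_\sigma\m=O(\varrho)$, $\pa_1\m=\w+O(\varrho)$, and
$\pa_2\m=i\w+O(\varrho)$, which gives \eqref{4.b}.

The function $\sigma\mapsto\m-Q(\lambda/y)$, with values in $L^2(\{|y|<r\})$, has
the derivative $\pa_\sigma\m$. Its $H^1(\TT)$ norm is thus at most $C\lambda$,
and \eqref{4.c} follows from the one-dimensional Sobolev embedding.

For \eqref{4.d}, we use the identity
\begin{equation}\label{4.BP}
  \frac12|\na_y\m|^2=\m\cdot(\pa_1\m\times\pa_2\m)
  +\frac12|\pa_1\m+\m\times\pa_2\m|^2
\end{equation}
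and consider the flux
$\Theta(\sigma,t)=\int\chi_1\,\m\cdot(\pa_1\m\times\pa_2\m)\,dy$. Let $\pa_*$
denote the derivative with respect to $\sigma$ or $t$ at fixed $y$. As the area
form of the sphere is closed,
$$
  \pa_*\big(\m\cdot(\pa_1\m\times\pa_2\m)\big)
  =\pa_1\big(\m\cdot(\pa_*\m\times\pa_2\m)\big)
  +\pa_2\big(\m\cdot(\pa_1\m\times\pa_*\m)\big).
$$
Hence, $|\pa_*\Theta|\le C\int_{r/2<|y|<r}|\pa_*\m||\na_y\m|\,dy$. By
\eqref{4.a}, the $L^2$ norm of $\na\m$ over $\{r/2<|y|<r\}$ is $O(\lambda)$.
Together with the bound on $\dot\m$, this shows that
$$
  \int_\TT|\pa_\sigma\Theta|\,d\sigma\le C\lambda^2,\quad
  \int_0^{t_1}\!\!\int_\TT|\pa_t\Theta|\,d\sigma dt\le C\lambda^2.
$$
The flux of $\m_\lambda$ equals $4\pi+O(\lambda^2)$. By \eqref{hypo.4}, the mean
of $\Theta(\cdot,0)$ over each component of $\TT$ is $4\pi+O(\lambda)$.
Consequently, $\Theta=4\pi+O(\lambda)$ for all $(\sigma,t)$. Now \eqref{4.d}
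follows from \eqref{4.BP} and \eqref{4.b}.
\end{proof}

\subsection{Regularity up to time $T$ and end of the proof}\label{sec.end}

We need two consequences of standard parabolic theory.

\begin{lemma}[Local theory]\label{lem.loc}
Let \eqref{hypo.4}-\eqref{hypo.5} hold. Problem \eqref{1.m}-\eqref{1.s} has a
unique local smooth solution. It can be continued beyond any time $t_1\le T$ up
to which $\|\na\m\|_\infty$ stays bounded. If $\lambda\|\na\m\|_\infty\le L$ on
$[0,t_1]$, then the maps $\m(x_0+\lambda\,\cdot\,,t)$ are bounded in
$C^{1,1/2}(\R^3)$, uniformly in $\lambda$, $x_0$, and $t\le t_1$, by a constant
depending on $L$.
\end{lemma}

\begin{proof}
Multiplying \eqref{1.m} by $\alpha-\m\times$ gives the strongly parabolic system
\begin{equation}\label{5.LL}
  (1+\alpha^2)\pa_t\m=\alpha\Delta\m-\diver(\m\times\na\m)
  +\alpha|\na\m|^2\m+\mathbf f,
\end{equation}
where $\mathbf f$ is polynomial in $\m$ and affine in
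$((\bv\cdot\na)\m,\bH,\s)$. The operator $\cH$ is bounded in every $H^k$, and
the coupling to \eqref{1.s} is of order zero. Thus, local existence and
uniqueness follow by the $H^k$ energy method as in \cite{CaFa01,Mel12}. For
$k\ge3$, the product and commutator estimates give
$$
  \frac{d}{dt}\big(\|\m-\e_3\|_{H^k}^2+\|\s\|_{H^k}^2\big)
  \le C_k\big(\|\m-\e_3\|_{H^k}^2+\|\s\|_{H^k}^2\big),
$$
where $C_k$ depends on the solution only through $\|\na\m\|_\infty$,
$\|\bH\|_\infty$, and $\|\s\|_\infty$. The maximum principle for $|\s|^2$ yields
$\|\s\|_\infty\le C$. Furthermore,
$\|\bH\|_\infty\le C(\|\m-\e_3\|_2+\|\na\m\|_\infty)$, and $\|\m-\e_3\|_2\le C$
by Proposition \ref{prop.rel}. This proves the continuation criterion.

The map $\tilde\m(x,t)=\m(x_0+\lambda x,\lambda^2t)$ solves \eqref{5.LL} with
$\lambda^2\mathbf f$ in place of $\mathbf f$, and $|\na\tilde\m|\le L$. By the
Calder\'on-Zygmund inequality, $\|\bH\|_{10}\le C\|\m-\e_3\|_{10}\le C$. Hence,
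the last two terms of the rescaled equation are bounded in $L^{10}$ on unit
balls, uniformly in time. In particular, $\pa_t\tilde\m$ is locally bounded in
$L^\infty_tW^{-1,10}_x$. Together with the Lipschitz bound in space, this makes
$\tilde\m$ uniformly H\"older continuous in $(x,t)$. So the principal part
$(\alpha-\tilde\m\times)\Delta$ has uniformly H\"older continuous coefficients,
and the local $W^{2,1}_{10}$ estimate for parabolic systems
\cite[Chapter VII]{LSU68} applies. It holds up to $t=0$, since $\tilde\m(0)$ is
bounded in $C^2$ by \eqref{hypo.5}. The parabolic Sobolev embedding gives the
$C^{1,1/2}$ bound.
\end{proof}

The next lemma identifies all limits at the scale of the core.

\begin{lemma}[Limits at the core scale]\label{lem.core}
Consider a sequence $\lambda\to0$ of smooth solutions with admissible initial
data and times $t_\lambda\in[0,T]$, $t_\lambda\to t_0$, such that
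$\lambda\|\na\m\|_\infty\le L$ on $[0,t_\lambda]$.
\begin{enumerate}[\rm (a)]
\item For any $\sigma_\lambda\in\TT$, a subsequence of the maps
$(\sigma,y)\mapsto\m(\sigma_\lambda+\lambda\sigma,\lambda y,t_\lambda)$ converges
in $C^1_{\rm loc}(\R\times\CC)$ to $Q(1/(y-y_0))$ for some $y_0\in\CC$.
\item $\lambda\|\na\m(t_\lambda)\|_\infty\to2\sqrt2/\min_\sigma|\zeta(\sigma,t_0)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem.loc}, a subsequence converges in $C^1_{\rm loc}$ to some
map $\m_\infty$. After rescaling, the squared $L^2$ norm of the left-hand side of
\eqref{4.b} is at most $C\lambda^{-1}\|\varrho\|_2^2\le C\lambda$. Thus,
$\m_\infty$ is independent of $\sigma$ and holomorphic in $y$. Averaging
\eqref{4.d} gives
\begin{equation}\label{5.en}
  \frac{1}{2\lambda}\int_{|\sigma-\sigma_\lambda|<\lambda}
  \mathcal E(\sigma,t_\lambda)\,d\sigma\le4\pi+C\lambda,
\end{equation}
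so that $\frac12\int_\CC|\na\m_\infty|^2dy\le4\pi$. A holomorphic map from $\CC$
to the sphere with finite energy is rational, and its energy is $4\pi$ times its
degree. Therefore, $\m_\infty=Q(\psi)$, where $\psi$ is constant or a M\"obius
transformation. Rescaling \eqref{4.c} and passing to the limit, we obtain
$$
  \int_\CC|Q(\psi(y))-Q(1/y)|^2dy<\infty.
$$
This forces $\psi(\infty)=0$, that is, $\psi=c/(y-y_0)$ for some $c$,
$y_0\in\CC$. The integrand then equals $4|c-1|^2|y|^{-2}+O(|y|^{-3})$ at
infinity, and we conclude that $c=1$.

(b) The maximum of $|\na_yQ(1/y)|$ is $2\sqrt2$, and $z=y\zeta$. Applying (a) at
a minimum point of $|\zeta(\cdot,t_0)|$ gives the lower bound. For the upper
bound, let $x_\lambda$ be a maximum point of $|\na\m(t_\lambda)|$. By the lower
bound and Lemma \ref{lem.loc},
$$
  \int_{B_\lambda(x_\lambda)}|\na\m|^2dx\ge c\lambda
$$
for some $c>0$ independent of $\lambda$. If $d(x_\lambda)\ge2\lambda$, then
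\eqref{4.a} bounds this integral by $C\lambda^2/d(x_\lambda)^2$. Hence,
$d(x_\lambda)\to0$, and $x_\lambda$ has coordinates
$(\sigma_\lambda,\hat y_\lambda)$ with $\hat y_\lambda\to0$.

Suppose that $|\hat y_\lambda|/\lambda\to\infty$ along a subsequence. As in (a),
a further subsequence of the maps
$\m(\sigma_\lambda+\lambda\sigma,\hat y_\lambda+\lambda y,t_\lambda)$ converges
in $C^1_{\rm loc}$ to a map which is independent of $\sigma$. This map is not
constant, so it has positive energy. For fixed $R$, the discs
$\{|y|<R\lambda\}$ and $\{|y-\hat y_\lambda|<R\lambda\}$ are eventually disjoint
and contained in $\{\chi_1=1\}$. By (a), the energy in the first disc is
arbitrarily close to $4\pi$ if $R$ is large and $\lambda$ is small. This
contradicts \eqref{5.en}. Thus, $\hat y_\lambda/\lambda$ is bounded, and the
upper bound follows from (a).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm.main}]
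Fix $L>\max\{C_0,2\sqrt2/\min_{\TT\times[0,T]}|\zeta|\}$. Let $t_\lambda$ be the
supremum of all $t\le T$ such that the smooth solution exists and satisfies
$\lambda\|\na\m\|_\infty\le L$ on $[0,t]$. By Lemma \ref{lem.loc}, the solution
extends beyond $t_\lambda$. If $t_\lambda<T$, then
$\lambda\|\na\m(t_\lambda)\|_\infty=L$ by continuity. Lemma \ref{lem.core}(b)
shows that this cannot happen along any sequence of admissible data with
$\lambda\to0$. Hence, there exists $\lambda_0>0$ such that $t_\lambda=T$ for all
$\lambda<\lambda_0$. Now (i) follows from Proposition \ref{prop.rel}.

Lemma \ref{lem.core} now applies to arbitrary sequences of times in $[0,T]$,
which gives the second limit in (iii). Let $\mathcal K$ be the set of all
$C^1_{\rm loc}(\CC)$ limits of the maps $y\mapsto\m(\sigma,\lambda y,t)$ along
sequences $\lambda\to0$, with arbitrary $\sigma$, $t$, and admissible data. This
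set is compact, and the distance of these maps to $\mathcal K$ tends to zero
uniformly. By Lemma \ref{lem.core}(a), $\mathcal K$ consists of maps
$Q(1/(y-y_0))$. The numbers $y_0$ are bounded, since otherwise the constant
$\e_3$ would belong to $\mathcal K$. Choosing a closest element of $\mathcal K$
defines $y_\lambda(\sigma,t)$ and completes the proof of (iii).

It remains to show (ii). Estimates \eqref{4.a}, \eqref{4.b}, and \eqref{4.d} give
$\|\na\m\|_2\le C$. Let $u=\varrho+|\m-\m_\lambda|$, so that
$\|u\|_2\le C\lambda$ and $d|\na\m|\le C(u+|\m_\lambda-\e_3|)$. Using this
inequality twice,
$$
  \int_{\R^3}d|\na\m|^2dx\le C\int_{\R^3}\big(u+1_{\{d<\lambda\}}\big)|\na\m|\,dx
  +C\int_{\{d>\lambda,\,|y|<2r\}}\frac{\lambda}{d^2}\Big(u+\frac\lambda d\Big)dx
  \le C\lambda.
$$
In $\cT$, we have $dx=|\zeta|^2(1+O(d))\,d\ell\,dy$ and, by \eqref{4.b},
$|\na\m|^2=|\zeta|^{-2}|\na_y\m|^2+O(\varrho^2+d|\na\m|^2)$. Therefore,
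$$
  \frac12\int_{\R^3}\varphi|\na\m|^2dx
  =\int_{\Gamma_t}\varphi\,\mathcal E\,d\ell+O(\lambda\|\varphi\|_{W^{1,\infty}}),
$$
and (ii) follows from \eqref{4.d}.
\end{proof}

\section{Twisted rings}\label{sec.ring}

For equation \eqref{1.pure}, we have $\bv=0$ and $q=\mu=0$, and the string
equations can be solved explicitly on circles. By \eqref{1.V},
$V=(\alpha-i)\kappa/(1+\alpha^2)$. A circle thus moves along its axis and shrinks
according to
$$
  R(t)^2=R_0^2-\frac{2\alpha t}{1+\alpha^2},\quad
  0\le t<T_*:=\frac{1+\alpha^2}{2\alpha}R_0^2.
$$
In the Frenet frame, $\omega_0=\omega_1=0$. The Fourier coefficients of
$\zeta=\sum_j\zeta_j(t)e^{2\pi ij\sigma}$ solve
$(\alpha+i)\zeta_j'=(\frac12-j^2)R^{-2}\zeta_j$, which gives
\begin{equation}\label{6.zeta}
  \zeta_j(t)=\zeta_j(0)\Big(\frac{R(t)}{R_0}\Big)^{(j^2-1/2)(1-i/\alpha)}.
\end{equation}
So the core of an untwisted ring swells like $R^{-1/2}$, while the core of a ring
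with $j\neq0$ twists contracts like $R^{j^2-1/2}$.

For the upper bound on the lifespan, we follow the topological argument of Ding
and Wang \cite{DiWa07}. It uses the $\eps$-regularity theorem for the
three-dimensional LLG equation \cite{DiWa07,Mos02}, which we need in the
following form. There exist $\eps_0$, $C_1>0$, depending only on $\alpha$, such
that every smooth solution to \eqref{1.pure} in
$P=B_\rho(x)\times(t-\rho^2,t+\rho^2)$ satisfies
\begin{equation}\label{6.eps}
  |\na\m(x,t)|\le\frac{C_1}{\rho}\quad\mbox{if}\quad
  \frac{1}{\rho^3}\int_P|\na\m|^2\le\eps_0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.ring}]
By \eqref{6.zeta}, the core field has no zero for $t<T_*$. Theorem \ref{thm.main}
applies for every $T<T_*$, with $r$ and $C_0$ depending on $T$. Therefore,
$\liminf_{\lambda\to0}T_\lambda\ge T_*$.

Fix $T<T_*$. By Theorem \ref{thm.main}(ii), $\|\na\m(T)\|_2^2\le17\pi^2R(T)$ for
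small $\lambda$. This bound persists for later times, since \eqref{1.pure}
dissipates the exchange energy. Let $\rho=\Lambda R(T)$ with a large constant
$\Lambda$, and suppose that $T_\lambda>T+2\rho^2$. If $34\pi^2/\Lambda\le\eps_0$,
then \eqref{6.eps} applies at time $t=T+\rho^2$ for every $x$, and
$$
  \|\na\m(t)\|_3^3\le\frac{C_1}{\rho}\|\na\m(t)\|_2^2\le\frac{17\pi^2C_1}{\Lambda}.
$$
Whitehead's integral formula and the Sobolev inequality bound the Hopf invariant
of $\m(t)$ by $C\|\na\m(t)\|_3^4$. This integer thus vanishes if $\Lambda$ is
large enough, depending only on $\alpha$.

On the other hand, the Hopf invariant is conserved by smooth solutions. At $t=0$,
it is the linking number of the preimages of the regular values $-\e_3$ and
$\e_1$. These are the curves $\{y=0\}$ and $\{y=\lambda\}$, whose linking number
is $\pm j\neq0$. This contradiction shows that $T_\lambda\le T+2\Lambda^2R(T)^2$
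for small $\lambda$. Letting $\lambda\to0$ and then $T\to T_*$ finishes the
proof.
\end{proof}

\begin{remark}[Pinching of the core]\label{rem.pinch}\rm
The condition $|\zeta|>0$ can fail before the curve becomes singular. Let
$\zeta(\sigma,0)=c+e^{2\pi i\sigma}$ with $0<c<1$. By \eqref{6.zeta},
$$
  \min_\sigma|\zeta(\sigma,t)|=\big|(R/R_0)^{1/2}-c(R/R_0)^{-1/2}\big|.
$$
The core field thus vanishes at a single point at the time $T_p<T_*$ defined by
$R(T_p)=cR_0$. By Theorem \ref{thm.main}(iii),
$$
  \lim_{t\uparrow T_p}\,\lim_{\lambda\to0}\lambda\|\na\m(t)\|_\infty=\infty.
$$
At $T_p$, the winding number of $\zeta$ jumps from one to zero, whereas a smooth
solution keeps its Hopf invariant. We therefore expect a point singularity near
that time for small fixed $\lambda$. This is not proved here, because the
constants in Lemma \ref{lem.AM} degenerate as $\zeta\to0$.
\qed
\end{remark}

\end{document}
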